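\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{defi}[lemm]{Definition}
\def\Diff{\operatorname{Diff}^1(M)}
\def\Inv{\operatorname{Inv}}
\def\dist{\operatorname{dist}}
\def\cU{\mathcal U}
\def\cS{\mathcal S}
\def\cC{\mathcal C}
\def\BB{\mathbb B}
\def\ve{\varepsilon}
\def\Om{\Omega}
\def\Ga{\Gamma}
\def\la{\lambda}

\title{Hyperbolicity versus zero Lyapunov exponents for $C^1$-generic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a $C^1$-generic diffeomorphism of a closed manifold of any dimension is uniformly hyperbolic, unless it has a non-hyperbolic ergodic measure or a minimal set carrying two ergodic measures of different indices. Generically, then, every failure of hyperbolicity is detected by a vanishing Lyapunov exponent. This gives the generic form of the D\'\i az--Gorodetski conjecture for partially hyperbolic diffeomorphisms with two-dimensional center, and for three-dimensional diffeomorphisms with a dominated splitting.

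The proof rests on a perturbation that, away from robust heterodimensional cycles, removes all the tangencies near an aperiodic non-uniformly hyperbolic set at once.

\medskip
\noindent{\bf keywords:} aperiodic class, dominated splitting, heterodimensional cycle, homoclinic tangency, Lyapunov exponent, minimal set.
\end{abstract}

\section{Introduction}

\subsection{Framework and general setting}

A diffeomorphism of a closed manifold $M$ is \emph{hyperbolic} if its chain recurrent set is hyperbolic, that is, if it satisfies Axiom A and has no cycles. Two mechanisms are known to prevent hyperbolicity on open subsets of $\Diff$: robust heterodimensional cycles and robust homoclinic tangencies. Bonatti and D\'\i az showed that, generically, a homoclinic class with saddles of different indices produces the first one \cite{BD1}, and also the second one if it lacks domination \cite{BD2}. Their work is aimed at the following conjecture.

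\begin{conj}[Bonatti, see \cite{B,BD2}]\label{c.1}
Hyperbolic diffeomorphisms and diffeomorphisms with a robust cycle together form a dense subset of $\Diff$.
\end{conj}

Its ergodic counterpart is due to D\'\i az and Gorodetski \cite{DG}. We state it in generic form.

\begin{conj}\label{c.2}
A $C^1$-generic diffeomorphism is hyperbolic or has an ergodic measure with a zero Lyapunov exponent.
\end{conj}

Both conjectures hold for tame diffeomorphisms. Cheng, Crovisier, Gan, Wang and Yang proved that every non-hyperbolic homoclinic class of a generic diffeomorphism carries a non-hyperbolic ergodic measure \cite{CCGWY}. The remaining difficulty lies in the aperiodic classes. These have no periodic orbit to follow under perturbation, and their exponents need not vanish: there are locally generic aperiodic classes whose only invariant measure is hyperbolic \cite{BCS}. One has to exclude that such classes persist by themselves, sustained only by tangencies that appear at smaller and smaller scales.

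\subsection{Zero exponents}

The \emph{index} of a hyperbolic ergodic measure is its number of positive exponents.

\begin{theo}\label{t.main}
Let $M$ be a closed manifold. Every diffeomorphism $f$ in a residual subset of $\Diff$ has one of the following properties:
\begin{enumerate}
\item[\rm(a)] $f$ is hyperbolic;
\item[\rm(b)] $f$ has a non-hyperbolic ergodic measure;
\item[\rm(c)] $f$ has a minimal set carrying two hyperbolic ergodic measures of different indices.
\end{enumerate}
\end{theo}

For an invariant measure $\mu$ put $\la_j(\mu)=\int\la_j(x)\,d\mu$, where $\la_1\ge\dots\ge\la_d$ are the Lyapunov exponents and $d=\dim M$.

\begin{coro}\label{c.zero}
A $C^1$-generic diffeomorphism is hyperbolic if and only if no transitive set carries an invariant measure $\mu$ with $\la_j(\mu)=0$ for some $j$.
\end{coro}

\begin{coro}\label{c.dg}
Conjecture~\ref{c.2} holds among partially hyperbolic diffeomorphisms with center of dimension at most two, and among diffeomorphisms of three-manifolds with a dominated splitting.
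\end{coro}

We do not prove Conjecture~\ref{c.1}. We obtain Conjecture~\ref{c.2} in full generality only up to alternative (c); equivalently, the measure in Corollary~\ref{c.zero} is not shown to be ergodic.

Theorem~\ref{t.main} is a consequence of a local result that requires no genericity. A compact invariant set $X$ without periodic points is \emph{critical} if it has a dominated splitting $E^{ss}\oplus E^c\oplus E^{uu}$, with $E^{ss}$ uniformly contracted and $E^{uu}$ uniformly expanded (both may be trivial), such that:
\begin{itemize}
\item[(C1)] either $\dim E^c=2$, or $\dim E^c>2$ and areas in $E^c$ are uniformly contracted;
\item[(C2)] every ergodic measure on $X$ has one positive exponent in $E^c$, and the other exponents in $E^c$ are negative;
\item[(C3)] over no non-empty compact invariant subset of $X$ does $E^c$ have a dominated splitting whose dominating bundle is a line.
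\end{itemize}

\begin{theo}\label{t.local}
Suppose that $f$ is not a limit of diffeomorphisms with robust heterodimensional cycles. Let $X$ be a critical set and $\cU$ a neighborhood of $f$. Then $X$ has a neighborhood $U$ with the following property.

For every compact $W\subset U$ and every neighborhood $V$ of $W$ there is $g\in\cU$ such that the chain recurrent points whose orbits stay in $W$ form a hyperbolic set. One can take $g$ arbitrarily $C^0$-close to $f$, and arbitrarily $C^1$-close to $f$ outside $V$.
\end{theo}

\subsection{Newhouse domains}

The scenario addressed here is the one where homoclinic classes behave well but accumulate on an aperiodic set without domination. It was isolated for surfaces in \cite{ABCD}, and it corresponds to the third part of the Newhouse domain described in \cite{BD2}. Moreira proved that regular Cantor sets have no $C^1$-stable intersections \cite{M}. This deals with the tangencies of one fixed horseshoe of a surface.

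Two recent announcements, which their authors describe as not fully verified, are close to our subject. F.~Yang and J.~Yang \cite{YY} announce the Palis conjecture, which concerns diffeomorphisms far from tangencies. Shinohara \cite{S} announces the density of hyperbolicity on surfaces. We use neither result. We do borrow from the outline in \cite{S} the following plan: pass to a piecewise smooth hyperbolic model, insert sinks, arrange that orbits visit the creases only once, and push the invariant set off the creases. The last step, and the counting of multiple coincidences, go back to \cite{M}.

That outline is two-dimensional, and two new problems arise in higher dimensions. First, the stable and unstable laminations may be blenders, and then tangencies cannot be removed. We prove that without cycles the entropy of the model can be made strictly smaller than its weakest exponents. Second, the dynamics is not conformal, so small dimension does not give gaps at every point and scale. We create these gaps by a random perturbation.

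\medskip
Section~\ref{s.def} fixes notation and lists the tools we quote. Section~\ref{s.models} constructs the models. Section~\ref{s.holes} opens holes in them, and Section~\ref{s.thin} uses the holes to obtain the entropy inequality. Section~\ref{s.contacts} removes the creases and proves Theorem~\ref{t.local}. Theorem~\ref{t.main} and its corollaries are proved in Section~\ref{s.generic}.

\section{Definitions and notations}\label{s.def}

We write $R(f)$ for the chain recurrent set and $\Inv_f(W)$ for the maximal invariant set in $W$. A chain class is \emph{aperiodic} if it contains no periodic point. A \emph{robust cycle} will mean a $C^1$-robust heterodimensional cycle. We use the following four results.

\begin{description}
\item[Strong homoclinic intersections \cite{BD1}.] Suppose that a periodic orbit has exactly one multiplier of modulus one, and that its strong stable and strong unstable manifolds meet outside the orbit. Then the diffeomorphism is a limit of diffeomorphisms with robust cycles.

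\item[Uniform connecting lemma \cite{W}.] Given a neighborhood $\cU$ of $f$, there are a smaller neighborhood $\cU_0$ and constants $n$, $K$, $\delta_0$ with the following property. Let $g\in\cU_0$, and let $B$ be a ball of radius less than $\delta_0$ whose first $n$ iterates are disjoint. Let $p,q$ lie outside these iterates. Assume that the forward orbit of $p$ and the backward orbit of $q$ meet the concentric ball $K$ times smaller. Then some diffeomorphism in $\cU$, equal to $g$ outside these iterates, has $q$ on the forward orbit of $p$.

\item[Isotopic Franks lemma \cite{G2}.] Consider a path of cocycles over a periodic orbit that starts at $Dg$, stays $\ve$-close to it, and has strong stable and strong unstable directions of fixed dimensions. Its endpoint is realized by an $O(\ve)$-perturbation supported arbitrarily near the orbit. The perturbation keeps prescribed points in the corresponding strong manifolds.

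\item[Towers \cite{Sz}.] Let $X\subset M$ be compact, invariant and without periodic points. For every $T$ it is covered by at most $2(d+1)$ towers $\bigcup_{0\le j<T}f^j(Z)$, where $Z$ is closed and the $T$ levels of each tower are disjoint.
\end{description}

\noindent{\bf Standing notation.} In Sections~\ref{s.models}--\ref{s.contacts} we fix $f$, $X$ and $\cU$ as in Theorem~\ref{t.local}, and we assume that $\cU$ contains no robust cycle. All the perturbations we make have Lipschitz size at most a fixed multiple of a number $\ve>0$. A diffeomorphism within that distance of $f$ is \emph{admissible}.

We take $\ve$ so small that two further uses of the connecting lemma and one of the Franks lemma keep an admissible diffeomorphism in $\cU$. We also require that the splitting, the uniformity of the strong bundles and (C1) persist for such perturbations near $X$.

Birkhoff sums are denoted by $S_n$. The letters $C$ and $c$ stand for large and small positive constants.

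\section{Hyperbolic models}\label{s.models}

\subsection{Models}

Fix a $C^\infty$ diffeomorphism $F$ very $C^1$-close to $f$. A \emph{model} is a homeomorphism $G(x)=\exp_{F(x)}\mathcal V(x)$, where $\mathcal V$ is $C^0$-small and $O(\ve)$-Lipschitz, together with a compact set $W$. We require that $M$ be a finite union of compact pieces $P_i$ with disjoint interiors, and that $G|_{P_i}$ extend to a $C^\infty$ \emph{branch} $G_i$ on a neighborhood of $P_i$.

The pieces are bounded by finitely many compact smooth hypersurfaces, the \emph{walls}, whose union is the \emph{crease set} $\Ga$. The boundaries and the intersections of the walls lie in a finite union $\Ga'$ of submanifolds of codimension two. Exactly two pieces meet at a point of $\Ga\setminus\Ga'$. Mollifying $\mathcal V$ in an arbitrarily small neighborhood of $\Ga$ gives an admissible diffeomorphism, which we call a \emph{smoothing}.

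Let $\Om_\tau$ be the compact space of labelled orbits $\omega=(x_k,i_k)_{k\in\mathbb Z}$ such that
\[
x_{k+1}=G_{i_k}(x_k),\qquad \dist(x_k,P_{i_k}\cap W)\le\tau .
\]

\begin{defi}
The model is \emph{hyperbolic} if the cocycle $DG_{i_0}(x_0)$ over $\Om_0$ has a dominated splitting $E^s\oplus E^{cu}\oplus E^{uu}$, where $E^s$ is contracted and $E^{cu}$ is an expanded line in the center bundle, and if every wall through $x_0$ is transverse to $E^{cu}(\omega)$.
\end{defi}

These properties extend to $\Om_\tau$ for small $\tau$. They persist when $G$ is followed by a smooth diffeomorphism $C^1$-close to the identity. The usual hyperbolic theory applies to sequences of branches: there are local manifolds $W^s_{loc}(\omega)$ and $W^u_{loc}(\omega)$, and labelled pseudo-orbits near $\Om_\tau$ are shadowed.

In particular there are $\varrho>0$ and $\la<1$ with the following property. If two such pseudo-orbits have the same labels, stay $\varrho$-close on $[m,n]$, and have errors at most $e_j$, then
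\begin{equation}\label{e.shadow}
\dist(x_k,x_k')\le C\Big(\la^{k-m}+\la^{n-k}+\sum_j\la^{|k-j|}e_j\Big).
\end{equation}
For each length we group orbit segments into \emph{classes}, using a maximal separated set of representatives. Segments in one class have the same labels and stay $\varrho$-close.

Put $E^u=E^{cu}\oplus E^{uu}$ and $a=\log\|DG|_{E^{cu}}\|$. If $\dim E^c=2$, let $-b$ be the logarithm of the contraction along the stable line of the center bundle. Otherwise put $b=a$. These functions have bounded distortion, their Birkhoff sums grow linearly, and by (C1)
\[
\|(DG^n|_{E^u})^{-1}\|\le Ce^{-S_na},\qquad \|DG^n|_{E^s}\|\le Ce^{-S_nb}.
\]
We call $e^{-S_na}$ and $e^{-S_nb}$ the \emph{weights} of a segment. Let $p_a$ and $p_b$ be the pressures of $-a$ and $-b$ on $\Om_0$. By expansivity they are attained by ergodic measures, and they are upper semicontinuous in $\tau$ and in the model.

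The model is \emph{thin} if $p_a<0$ and $p_b<0$. In that case there is $\theta<1$ such that, for small $\tau$ and all nearby models,
\begin{equation}\label{e.cov}
\text{the futures (pasts) stopped at weight $\delta$ form at most $C\delta^{-\theta}$ classes.}
\end{equation}

\subsection{Construction}

\begin{prop}\label{p.model}
There is a neighborhood $U$ of $X$ such that every compact $W\subset U$ carries a hyperbolic model. This model can be taken arbitrarily $C^0$-close to $f$ and equal to $F$ outside any given neighborhood $V$ of $W$.
\end{prop}

\begin{proof}
In this proof $k$ denotes bounds that depend only on $d$, and $c$, $C$ depend only on $d$, $f$, $\ve$. We choose $\eta>0$ very small compared with these constants.

\smallskip\noindent\emph{Step 1: windows.} Let $B_m^n$ be the derivative of $f$ on $E^c$ from time $m$ to time $n$. Put $\gamma(B)=\|B\|^2/|\det B|$ if $\dim E^c=2$, and $\gamma(B)=\|B\|^2$ otherwise. This function is submultiplicative. By (C1), when it is large so is the ratio of the first two singular values.

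Every forward orbit in $X$ contains times $t_1<t_2<t_3$ and $t_4<t_5$ such that
\begin{equation}\label{e.window}
\|B_{t_1}^{t_3}\|<\eta\,\|B_{t_1}^{t_2}\|\,\|B_{t_2}^{t_3}\|,\qquad \gamma(B_{t_4}^{t_5})>1/\eta .
\end{equation}
The second inequality follows from (C2). If the first never held, then $\log(\eta^2\|B_0^n\|^2/\|\wedge^2B_0^n\|)$ would be superadditive on the $\omega$-limit set. By (C2) it would grow linearly, uniformly on that set. By \cite{BG} this contradicts (C3). By compactness the five \emph{marks} $t_i$ can be taken in $[0,T)$, for some $T$.

Cover $X$ by towers of height $T$. Cover each base, with multiplicity at most $d+1$, by closed sets on which the marks can be chosen constant. The marked iterates of these sets have open neighborhoods $J\Subset J^+$ with two properties. Every orbit segment of length $3T$ near $X$ contains a window \eqref{e.window} with its five marks in $J$. It visits $J^+$ at most $k$ times.

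Fix $L\gg T$. Take $U$ so small that its fine pseudo-orbits of length $L$ closely follow orbits of $X$, and in particular are not periodic. Extend $E^c$ continuously to $U$.

\smallskip\noindent\emph{Step 2: layers.} Cover the part of $\overline J$ near $W$ by small coordinate cubes contained in $J^+\cap V$, with multiplicity at most $k$. Take each cube disjoint from its first $50T$ iterates. We treat the cubes one after the other, each with a triangulation much finer than the previous ones.

In each simplex $\Delta$ we take the pyramid function $\psi_\Delta$, which vanishes outside $\Delta$, is affine on the stellar subdivision, and has slopes comparable to one. We add to $\mathcal V$ the field $\psi_\Delta\,\mathbf a_\Delta$, where $\mathbf a_\Delta$ is a constant vector of size at most $\ve/k$, lying in $E^c$ at one point of $F(\Delta)$. This adds to the derivative a term $\mathbf a_\Delta\otimes\nu$, where $\nu$ is conormal to a facet of $\Delta$. Hence $E^c$ remains invariant up to an error that we can make negligible over $L$ steps. We therefore compute with the matrices induced on $E^c$.

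A time at which a labelled orbit lies in such a simplex is a \emph{move}. Every visit to $J$ will be a move. The intervals between moves are \emph{stretches}. Consider a window of length at most $20T$ whose ends are adjacent to visits to $J^+$. Let $P$ be its matrix and $\Pi$ the product of the norms of its stretches. We arrange that
\begin{equation}\label{e.mult}
\|P\|\ge c\,\Pi,\qquad \|\nu P\|\ge c\,\Pi
\end{equation}
for each unit conormal $\nu$ of a wall at the final point.

Suppose that this has been done for the earlier cubes. An orbit through a very small simplex of the new cube meets at most $k$ earlier simplices during $20T$ steps in each direction. So, up to negligible errors, at most $k$ matrices $A$ come from windows that end there. Likewise at most $k$ matrices $B$, or covectors $\nu B$, come from windows that start at the next step. Let $u_A$ be a most expanded output direction of $A$, and $\xi_B$ a most expanded input covector of $B$.

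First move the vertices of the subdivided triangulation so that every wall makes an angle at least $c$ with the nearby directions $u_A$. This is Thurston's jiggling \cite{T}: the vertices are placed in turn, and each has to avoid neighborhoods of at most $k$ hyperplanes. Then choose $\mathbf a_\Delta$ so that
\[
|\xi_B(Du_A)+\xi_B(\mathbf a_\Delta)\,\nu(u_A)|\ge c
\]
for all these $A$, $B$, all facets, and the at most $k$ values $D$ of the current derivative. Again this excludes at most $k$ thin slabs. It gives
\[
\|B(D+\mathbf a_\Delta\otimes\nu)A\|\ge c\|B\|\|A\|,\qquad \|\nu A\|\ge c\|A\|.
\]
A window meets the new cube at most once, and meets at most $k$ cubes in all. So \eqref{e.mult} follows by induction, with a constant independent of $\eta$ and $T$. A tiny translation makes the new walls transverse to the old ones.

\smallskip\noindent\emph{Step 3: hyperbolicity.} By \eqref{e.window} and submultiplicativity, every $3T$ steps contain a stretch whose first two singular values have ratio at least $\Lambda=c\,\eta^{-1/k}$. Choose a sequence $R_j$ of such stretches, one in each consecutive block of length $3T$. Let $u_j$, $\xi_j$ be their most expanded directions. Let $P_j$ be the matrix between $R_j$ and $R_{j+1}$, and $\Pi_j$ the product of its stretch norms.

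We have $\|P_j\|\le C\Pi_j$. Applying \eqref{e.mult} to $R_{j+1}P_jR_j$ gives $|\xi_{j+1}(P_ju_j)|\ge c\Pi_j$. Hence $R_{j+1}P_j$ maps the cone of width $\Lambda^{-1/2}$ about $u_j$ into the corresponding cone about $u_{j+1}$. It multiplies the norms of vectors in this cone by at least $c\Pi_j\|R_{j+1}\|$, and it multiplies areas by at most $C\Pi_j^2\|R_{j+1}\|^2/\Lambda$. By \cite{BG} the center bundle has a dominating line $E^{cu}$. The second inequality in \eqref{e.mult} shows that $E^{cu}$ is transverse to the walls.

Over $L$ steps there are at least $L/3T-1$ disjoint windows \eqref{e.window}, and all their marks are moves. So the logarithmic growth along $E^{cu}$ is at least
\[
\log\|B_0^L\|+\frac{L}{3T}\Big(\log\frac1\eta-C\Big)-C(T,\eta).
\]
An invariant measure on $\Om_0$ projects close to an invariant measure on $X$. By (C2) and subadditivity, it gives $\log\|B_0^L\|$ an integral at least $-1$. So the exponent along $E^{cu}$ is positive for every invariant measure, and $E^{cu}$ is uniformly expanded.

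If $\dim E^c>2$, the other center directions are contracted by (C1). If $\dim E^c=2$, apply the same estimate to $\|B\|/|\det B|=\|B^{-1}\|$.
\end{proof}

\subsection{Parameters}

If $G$ is followed by the flow of a vector field $\mathcal X$, the continuation of $x_j$ has derivative $\sum_k\mathcal G(j,k)\mathcal X(x_k)$, where $\|\mathcal G(j,k)\|\le C\la^{|j-k|}$. Fix $N_0$ so that the terms with $|j-k|\ge N_0$ are negligible.

\begin{lemm}\label{l.param}
Let $N\ge1$. After an arbitrarily small smooth perturbation of a hyperbolic model $G$, there is a finite-dimensional smooth family $G_t=h_t\circ G$, with $h_0=\mathrm{id}$, such that the maps $t\mapsto(x_0,x_j)$, $1\le j\le N$, are uniform submersions for all $\omega\in\Om_\tau$ with $x_0$ near $\Ga$.
\end{lemm}

\begin{proof}
A periodic orbit in $\Om_\tau$ that meets $\Ga$ is a hyperbolic periodic orbit of its branches. It can be moved off $\Ga$ by a perturbation near two of its points. There are finitely many such labelled orbits of bounded period. So we may assume that none of period at most $N+2N_0+1$ meets $\Ga$.

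If $x_0\in\Ga$, the points $x_k$, $-N_0\le k\le N+N_0+1$, are then distinct. Independent forcing at the times $0,1,j,j+1$ prescribes the variations of $x_0$ and $x_j$ arbitrarily. Small bumps at these points realize such a forcing, because their other visits are negligible. Finitely many bumps suffice by compactness.
\end{proof}

\section{Holes}\label{s.holes}

\subsection{Weakening a periodic orbit}

Let $G$ be a hyperbolic model and $Q$ a periodic orbit in $\Om_\tau$, of period $\pi$, disjoint from $\Ga$. We call $Q$ \emph{dissipative} if $S_\pi(a-b)\le\ve\pi/2$. This always holds when $\dim E^c>2$.

\begin{lemm}\label{l.path}
If $Q$ is dissipative, there is an $O(\ve)$-short path of cocycles $A_t$, $t\in[0,1]$, with $A_0=DG$, that changes only the center block and has the following property. The largest center multiplier is real and simple, with modulus greater than one for $t<1$ and equal to one for $t=1$. The other center multipliers have modulus less than one.
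\end{lemm}

\begin{proof}
We follow three paths in turn, and stop when the largest center multiplier reaches modulus one. First multiply the center blocks by a scalar that decreases to $e^{-\ve}$. From then on, the product of the two largest center multipliers is less than $1/d$ in modulus.

Next deform the blocks, keeping their determinants, to scalar multiples of the center blocks of $Df$. The return matrix is now $B_+B_-R$, with $\|B_+B_-\|\le C\eta\|B_+\|\|B_-\|$ by \eqref{e.window}.

Finally consider the trace of $(I+s_3M_3)B_+(I+s_2M_2)B_-(I+s_1M_1)R$ for $s\in[-1,1]^3$. For suitable rank-one matrices $M_i$ of norm $\ve$, the coefficient of $s_1s_2s_3$ is $\ve^3\|B_+\|\|B_-\|\|R\|$. This is larger than the modulus of the constant term. A multi-affine function of constant sign on the cube cannot have this property, so the trace vanishes somewhere. It cannot vanish while the largest multiplier has modulus at least one. Hence we stop on the way.
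\end{proof}

\begin{lemm}\label{l.escape}
Let $Q$ be dissipative. Fundamental domains of its local strong unstable and local stable manifolds have neighborhoods $V^{uu}$ and $V^s$ with the following property. No admissible diffeomorphism sufficiently $C^0$-close to $G$ has an orbit going from $V^{uu}$ to $V^s$.
\end{lemm}

\begin{proof}
Otherwise there are admissible $g_n\to G$ and orbit segments whose ends converge to points $q^{uu}$ and $q^s$ of these domains. Choose neighborhoods of the stable domain that shrink very slowly, and stop each segment when it first enters the corresponding one. The segments then avoid balls about $Q$ whose radii are much larger than any fixed power of $\dist_{C^0}(g_n,G)$.

By interpolation we make $g_n$ equal to $G$ in the halves of these balls. The manifolds $W^{uu}(Q)$ and $W^s(Q)$ of $g_n$ now pass arbitrarily close to $q^{uu}$ and $q^s$. Apply the uniform connecting lemma at $q^{uu}$ and then at $q^s$. This gives a point of $W^{uu}(Q)\cap W^s(Q)$ outside $Q$. Lemma~\ref{l.path} and the isotopic Franks lemma turn it into a strong homoclinic intersection of a neutral orbit. So $\cU$ contains a robust cycle, a contradiction.
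\end{proof}

\subsection{The surgery}

We perform a version of Smale's DA construction at a dissipative orbit $Q$, at a small scale $w$. Choose $t_1$ close to $1$, so that $A_{t_1}$ has the multiplier $\pm(1+\kappa_0)$ with $\kappa_0$ small. Linearize $G$ in balls of radius comparable to $w$ about the points of $Q$. Inside them replace it by $x\mapsto A_{t(|x|/w)}x$, where $t(\cdot)$ goes from $0$ to $t_1$ very slowly as a function of $\log|x|$.

Near one point of $Q$ the return map is now linear. Use eigencoordinates with adapted norms, rescaled by a small fixed multiple of $w$. The return map reads
\[
(z,y,v)\mapsto(\pm(1+\kappa_0)z,\ A^sy,\ A^{uu}v).
\]
Replace its first coordinate by
\[
\pm\big[(1+\kappa_0)z-\kappa_0\varphi(z)\chi(y,v)\big].
\]
Here $\chi$ is a bump function equal to $1$ for $|y|,|v|\le3$. The function $\varphi$ is odd and compactly supported, with $\varphi'(0)>1$, $\varphi(z)>z$ on $(0,1)$, $\varphi=1$ on $[1/2,2]$, and $\varphi'\le0$ on $[1/2,\infty)$. The origin becomes attracting along $z$, and saddles appear at $z=\pm1$. Put
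\[
H=\{|z|<3/4,\ |y|<1,\ |v|<1\},\qquad \BB=\{|z|\le1,\ |y|\le2,\ |v|\le2\}.
\]
We denote by $G^w$ the new map, with $W$ replaced by $W\setminus H$, and we call $H$ a \emph{hole}.

The \emph{zone} of $Q$ is a box of size comparable to $w$, about one point of $Q$, such that every lap around $Q$ that meets the modification starts in it. A \emph{run} is a maximal sequence of consecutive laps that start in the zone. Times outside runs are \emph{live}. The constants $C_1$, $\kappa_1$ below depend on the shape of the surgery but not on $w$. The constant $c$ depends on neither.

\begin{lemm}\label{l.surgery}
For small $w$, the model $G^w$ is hyperbolic and has the following properties.
\begin{enumerate}
\item[\rm(1)] Each run is preceded and followed by $c\log(1/w)$ live steps close to $Q$. Deleting the runs from an orbit gives a $C_1w$-pseudo-orbit of $G$.
\item[\rm(2)] A run of $j$ steps expands $E^u$, and contracts $E^s$, by a factor at least $C_1^{-1}e^{\kappa_1j}$. The runs of length $j$ fall into at most $C_1$ types. For orbits whose runs have the same types, \eqref{e.shadow} holds in live time, with a loss of $C_1$ for each run.
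\item[\rm(3)] For admissible diffeomorphisms sufficiently $C^0$-close to $G^w$, an orbit that leaves $\{|z|,|y|,|v|\le2\}$ through $|v|>2$ never enters $\BB$ again.
\end{enumerate}
\end{lemm}

\begin{proof}
Choose cones for the hyperbolic cocycles $A_t$, $t\le t_1$, depending continuously on $t$. In the interpolation region the derivative is close to $A_t$, and $t$ changes little in one step. So the cones are preserved and expanded. The same applies to position vectors. Hence an orbit crosses this region at most once in each direction during a run, and each crossing takes bounded time.

In the inner region the map is triangular and its derivative is $O(\kappa_0)$-close to a constant. The slope in $z$ is at least $1+\kappa_0$ where $|z|\ge1/2$ or $\chi=0$. The coordinates $(y,v)$ evolve hyperbolically. So an orbit that avoids $H$ spends only a bounded number of laps elsewhere, and a long run stays near one saddle orbit except for a bounded time. This gives the growth estimates in (2). Types are obtained by recording the bounded initial and final parts of the run, with precision a small multiple of $w$.

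Item (1) holds because leaving a ball of radius $O(w)$ about $Q$ takes time $c\log(1/w)$. The loss $C_1$ is absorbed during this time, which proves hyperbolicity.

An orbit as in (3) leaves the zone in a fixed cone about $E^{uu}$, since the center block alone was changed. By domination it then passes through $V^{uu}$. To return to $\BB$ it must pass through $V^s$. Lemma~\ref{l.escape} forbids this.
\end{proof}

When $\dim E^c=2$ we can also do all this for the inverse map. The constructions are uniform over compact families of pairs $(G,Q)$.

\subsection{Preimages of a hole do not overlap}

Near the saddle $z=1$, the unstable manifold is $\{y=0\}$ and its strong unstable leaves are the sets where $z$ is constant. The saddle $z=-1$ is treated in the same way. An arc in $\{y=0,\ 1<z\le2,\ |v|\le1\}$ is \emph{captured} if it is transverse to these leaves and some iterate of $G^w$ maps it into
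\[
\{v=0,\ 1/4\le z\le1/2,\ |y|\le1\}.
\]
We require that the orbits avoid $\Ga$ and carry the unstable cones, so that the image of $\{y=0\}$ is a graph over $(z,v)$.

\begin{lemm}\label{l.disjoint}
For two captured arcs, only countably many values of $z$ are taken at distinct points of the two arcs.
\end{lemm}

\begin{proof}
Otherwise we find distinct points $x$, $x'$ of the arcs on one strong unstable leaf. We can take them on different orbits, because a return to $\{y=0\}$ expands the coordinate $z$. Work with a smoothing that does not affect these orbits. By Lemma~\ref{l.surgery}(3), neither orbit meets $\BB$ before its final passage.

Modify the first coordinate of the return map in a tiny neighborhood of $\BB$. For $|y|,|v|\le1$ make it, up to the sign, the identity on $[-1,1]$, and keep it repelling outside. This has size $O(\kappa_0)$. The points $x$, $x'$ remain on one leaf. Their backward orbits converge to the end $z=1$ of the neutral segment. Their forward orbits converge to interior points $z_x$, $z_{x'}$, and we may assume $0<z_x\le z_{x'}$. The segment and the orbit of $x$ form a partially hyperbolic set with one-dimensional center.

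Now add an outward drift of tiny size $\sigma$ along the segment. The orbit of $x$ then crosses the segment from $z_x$ to its end in about $1/\sigma$ laps, and continues along the unstable manifold of the end. Corrections of size $o(1)$, at $x$ and at a fixed point of its forward orbit, make $x$ periodic. Its center exponent tends to zero with $\sigma$. So a further perturbation of size $o(1)$ of the slope in $z$ makes its center multiplier $\pm1$.

The strong unstable manifold of this periodic orbit passes $o(1)$-close to $x'$. So does its strong stable manifold, because the orbit passes $o(1)$-close to $z_{x'}$. The orbit itself stays away from $x'$. A small bump at $x'$ creates a strong homoclinic intersection, hence a robust cycle in $\cU$. This is a contradiction.
\end{proof}

\section{Thin models}\label{s.thin}

\begin{prop}\label{p.thin}
Every hyperbolic model can be made thin by arbitrarily $C^1$-small perturbations and finitely many surgeries at arbitrarily small scales.
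\end{prop}

We first show that measures of non-negative pressure stay away from the creases, with constants that do not depend on the surgery. They are then linked to a hole, and this contradicts Lemma~\ref{l.disjoint}.

\subsection{Regular times}

Let $G_t$ be the family of Lemma~\ref{l.param}. For $t$ in a small cube the constants of hyperbolicity are uniform. Fix $\vartheta\ll|\log\la|$.

Given $N$ and $w$, let $[t]$ be the point of the lattice of mesh $w^2$ nearest to $t$. Perform the surgery at all dissipative orbits of $G_{[t]}$ in $\Om_\tau$ with period at most $N$ and distance at least $e^{-\vartheta N}/10$ from $\Ga$. Compose the result with $h_t\circ h_{[t]}^{-1}$, and call it $G_{t,w}$. We also allow the case with no surgery at all.

From now on time is live time. Let $n_w=C\log(1/w)$, with $\la^{n_w/2}\le w^3$. Given $n_0$, an interval $[j-n,j+n]$ is \emph{bad} for an orbit in either of two cases:
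\begin{itemize}
\item $n\ge n_0$ and $\dist(x_j,\Ga)<e^{-\vartheta n}$;
\item $n=2n_w$ and, around time $j$, the orbit follows a surgered periodic orbit for $c\log(1/w)$ steps.
\end{itemize}
A time is \emph{regular} if it lies in no bad interval. If $0$ is regular, then there is no run within time $n_w$, and
\begin{equation}\label{e.margin}
\dist(x_j,\Ga)\ge e^{-\vartheta\max(n_0,|j|)}\quad\text{for all }j.
\end{equation}

\begin{lemm}\label{l.regular}
For every $\varsigma>0$ and every sufficiently small $\delta>0$ the following holds. Let $p\ge0$, and let $t_0$ satisfy $p_a,p_b<p+\delta$. Then there is $n_0$ such that, for every $N$ and every small $w$, some $t$ near $t_0$ has this property. If $\mu$ is an ergodic measure of $G_{t,w}$ with $h(\mu)-\int a\,d\mu\ge p$, then
\begin{enumerate}
\item[\rm(1)] its typical orbits have regular times of density at least $1-\varsigma$;
\item[\rm(2)] the live average of $a-b$ is at most $C\delta$.
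\end{enumerate}
\end{lemm}

\begin{proof}
Restrict $t$ to a small cube about $t_0$, with normalized Lebesgue measure. By Lemma~\ref{l.surgery}(1), the live part of an orbit is shadowed by an orbit of $G_{t_0}$ in $\Om_\tau$. The \emph{code} of a segment consists of the class of this shadow, together with the positions, lengths and types of the runs.

Give a run of $j$ steps a weight proportional to $e^{-\kappa_1j}$, normalized so that the sum over all lengths and types is $\delta$. The weight of a code is the product of these numbers and of the weight of the shadow. Then the codes of length $n$ have total weight at most
\begin{equation}\label{e.total}
Ce^{(p+2\delta)n},
\end{equation}
both for $a$ and for $b$, with $C$ independent of $N$ and $w$. Runs are $c\log(1/w)$ apart. So for small $w$ the true weight of a long segment is at most $e^{2\delta n}$ times the weight of its code.

Fix a code on $[-n,n]$ and put $\rho=e^{-\vartheta n}$. We claim that it is realized with $\dist(x_0,\Ga)<\rho$ with probability at most $C\rho^{1/4}$.

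By \eqref{e.shadow}, the continuation for $G_t$ of a representative of the shadow must be $C(\rho+w^{3/4})$-close to $\Ga$. By Lemma~\ref{l.param} this has probability at most $C(\rho+w^{3/4})$. That proves the claim when $\rho\ge w^3$.

If $\rho<w^3$, the nearest run is at distance at least $c\log(1/w)$ from time $0$. The surgery is constant on each lattice cell of parameters. By Lemma~\ref{l.surgery}(2), the submersion estimate holds on such a cell for $G_{t,w}$ itself. The probability is at most $C_1\rho/w^2\le\rho^{1/4}$, and the claim follows.

A segment that follows one of finitely many periodic orbits for $c\log(1/w)$ steps has weight at most a fixed positive power of $w$. Together with the claim and \eqref{e.total}, this gives $\zeta>0$, independent of $\delta$, such that the expected weight of the codes of bad intervals of length $2n$ is at most $Ce^{2(p+2\delta)n-2\zeta n}$. By Markov's inequality there is $n_0$, independent of $N$ and $w$, such that for some $t$ this weight is at most
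\begin{equation}\label{e.bad}
e^{2(p+2\delta)n-\zeta n}\quad\text{for all }n\ge n_0.
\end{equation}
We take $n_0$ large in terms of $\delta$ and $\varsigma$.

Let $\mu$ be as in the statement. It is not carried by one of the new saddles, since these have negative pressure. Codes determine orbits up to the expansivity scale. So, by Katok's entropy formula \cite{K}, the codes of typical segments of great length $n$ have total $a$-weight at least $e^{(p-3\delta)n}$. Comparing with \eqref{e.total} for $b$ gives (2).

If (1) failed, Vitali's lemma would give, in each typical segment, disjoint bad intervals covering a proportion at least $\varsigma/4$. There are at most $n/n_0$ of them. Their positions, and the constants in \eqref{e.total}, therefore contribute a factor at most $e^{\delta n}$. By \eqref{e.total} and \eqref{e.bad}, the total weight is at most $e^{(p+3\delta-\zeta\varsigma/8)n}$. This is a contradiction when $\delta\ll\zeta\varsigma$.
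\end{proof}

\subsection{Loops}

Cover $M$ by $\mathcal T$ balls of radius $r_1\ll e^{-\vartheta n_0}$. A \emph{loop} is an orbit segment between two regular times at which the orbit lies in the same ball.

As in Katok's closing lemma \cite{K}, loops based at one ball can be concatenated. At distance $j$ from the nearest junction, the shadowing orbit is within $Cr_1\la^{j/2}$ of the loop. By \eqref{e.margin} it avoids $\Ga$, so it is a true orbit. The error is at most $w^2$ during the runs, which are therefore preserved.

\begin{lemm}\label{l.finite}
Suppose that a surgered orbit $Q$ was obtained by closing a loop based at a ball $B$. Then every separated family of loops based at $B$ has finite total $a$-weight.
\end{lemm}

\begin{proof}
In this proof constants may depend on $w$. For each loop, concatenate the past of $Q$, the loop, and the future of $Q$. A piece of the local unstable disk through $B$ follows the loop and then crosses the stable manifold of $Q$ transversely. By regularity, this concatenation creates no visit to a zone near the ends of the loop.

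After a bounded number of further laps, the image contains a graph over $\{|z|,|v|\le2\}$ with $|y|\le1$. This graph contains the arcs $\{v=0,\ 1/4\le\pm z\le1/2\}$. Pull them back to the initial disk, and then for a bounded time along the past of $Q$. They enter $\{y=0\}$. By Lemma~\ref{l.surgery}(3) they do so outside $|z|\le1$, at a definite distance from it. Keeping the appropriate sign, we obtain a captured arc at one of the two saddles.

The arc is tangent to the backward invariant cone that is complementary to the strong unstable cone. By bounded distortion, its projection to the $z$-axis has length at least a constant times the weight of the loop.

A point of the arc determines the length of the loop up to a bounded ambiguity. It also determines the loop itself, except for a bounded time at its ends. So each point lies in boundedly many arcs. By Lemma~\ref{l.disjoint}, almost every $z$ lies in boundedly many projections, and the sum of their lengths is finite.
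\end{proof}

\begin{lemm}\label{l.infinite}
Let $\mu$ be ergodic, with $h(\mu)-\int a\,d\mu\ge p\ge0$. Suppose that the set $A$ of regular points in a ball $B$ has positive measure. Then there is a separated family of loops based at $B$ whose members of length at least $k$ have total weight at least $ce^{kp}$, for every $k$.
\end{lemm}

\begin{proof}
Here we use real time. For each length take a maximal separated set of loops, at a scale below the expansivity constant. Partition $A$ according to the $k$-th return time and the nearest loop of that length. This partition generates for the $k$-th return map. By Abramov's formula its entropy is at least $kh(\mu)/\mu(A)$. The mean of the sum of $a$ along these returns is $k\int a\,d\mu/\mu(A)$. Jensen's inequality and bounded distortion give the result.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.thin}]
Take $\varsigma,\delta\ll\ve$, and $N\gg n_0+\mathcal T/\ve$ once $n_0$ is known.

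We first note that a measure $\mu$ as in Lemma~\ref{l.regular} yields a dissipative periodic orbit of period at most $N$, based at a ball as in Lemma~\ref{l.infinite}. In a segment of length $N$, join the first regular time to the last regular time in the same ball, and repeat from the next regular time. This gives at most $\mathcal T$ loops. They cover all the regular times of the segment, with at most $\mathcal T$ exceptions. By Lemma~\ref{l.regular}, the average of $a-b$ on some such loop is at most $\ve/4$. This loop contains no run. Closing it gives a dissipative orbit $Q$ at distance at least $e^{-\vartheta N}/2$ from $\Ga$.

Let $p$ be the infimum of $\max(p_a,p_b)$ over a small open cube of parameters. Suppose that $p>0$. Choose $t_0$ where this maximum is less than $p+\delta$, and apply Lemma~\ref{l.regular} without surgery. For the resulting $t$ the maximum is at least $p$. Reversing time if necessary, we get $\mu$ with $h(\mu)-\int a\,d\mu\ge p$, and an orbit $Q$ as above.

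By Lemma~\ref{l.infinite}, the loops of some length $n$ have total weight exponentially large in $n$. Keep those that remain separated after concatenation, which loses a bounded factor, and discard at most $n$ of them. Their concatenations then form a horseshoe of positive pressure that avoids $Q$. A surgery at $Q$ with tiny $w$ does not affect this horseshoe. The finite concatenations are loops of infinite total weight, and the proof of Lemma~\ref{l.finite} applies to them. This contradiction shows that $p\le0$.

Now apply Lemma~\ref{l.regular} with $p=0$ and with the surgeries. If $p_a\ge0$ for $G_{t,w}$, we get $\mu$ and $Q$ as above. The orbit $Q$ is one of the surgered orbits, so Lemmas~\ref{l.finite} and~\ref{l.infinite} contradict each other. Hence $p_a<0$.

If $\dim E^c>2$ we are done. Otherwise apply the same argument to the inverse of the new model, to obtain $p_b<0$. Take the new $\delta$ much smaller than $|p_a|$. The bound \eqref{e.total}, with $p_a$ in place of $p$, then shows that $p_a$ stays negative.
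\end{proof}

\section{Removing the creases}\label{s.contacts}

\begin{prop}\label{p.contacts}
If $G$ is thin, there is a smooth diffeomorphism $h$, arbitrarily $C^1$-close to the identity, such that no orbit of $h\circ G$ contained in $W$ meets $\Ga$.
\end{prop}

Let $\ve'$ be the size allowed for $h$. We choose constants, each very small in terms of the previous ones and of $\ve'$:
\[
1-\theta\gg c_0\gg\kappa\gg\alpha\gg\alpha_1\gg\beta_0\gg\beta_1\gg1/m\gg\beta,\qquad N_1\gg 1/\beta .
\]
Then we let $r\to0$, and put
\[
L=\log(1/r),\qquad N=c_0L,\qquad \delta=r^{\beta_1},\qquad s=r^\beta,\qquad \sigma=s^{m+1}.
\]

\subsection{Single visits}

Use Lemma~\ref{l.param} with $N_1$ in place of $N$. By \eqref{e.cov}, at precision $\rho$ there are at most $C\rho^{-2\theta}$ possibilities for $(x_0,\dots,x_{N_1})$. Each of the events $x_0\in\Ga'$ and $(x_0,x_j)\in\Ga\times\Ga$ has codimension two, so it occurs at precision $\rho$ with probability $O(\rho^2)$. As $\theta<1$, after a small perturbation we may assume the following, for small $\tau$:
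\begin{equation}\label{e.sparse}
\text{orbits in $\Om_\tau$ avoid a neighborhood of $\Ga'$, and their visits near $\Ga$ are $N_1$ apart.}
\end{equation}

Take an $s$-net and bump functions $\chi_i$, equal to $1$ on the ball of radius $Cs$ about the $i$-th point of the net and supported in the double of that ball. Let $h_v$ be the displacement by $\sum v_i\chi_i$, where the $v_i$ are independent and uniformly distributed in the ball of radius $\sigma$. It is $C^m$-close to the identity. The orbits of $G_v=h_v\circ G$ are $C\sigma$-close to orbits of $G$, and their weights over $CL$ steps are comparable.

We now describe how to find independent variables along an orbit. Let $\cS$ be a set of $O(L)$ points that contains the periodic points of period at most $N_0$. Follow an orbit, forward or backward, until the first step $k$ at which its distance to $\cS$ exceeds $C'sk$, where $C'\gg C$. Call this point \emph{fresh}. A bump centered there is met neither near $\cS$ nor earlier along the orbit. The orbit does not return to it within $N_0$ steps.

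\begin{lemm}\label{l.fresh}
The segments of length at most $CL$ that end at their first fresh point, or have none, fall into at most $r^{-C\beta}$ classes. This includes recording their last point with precision $s$.
\end{lemm}

\begin{proof}
Cut the segment into $O(1/\beta)$ blocks of length $c\log(1/s)$. Each block starts $CsL$-close to one of $O(L)$ points. Given this point and the labels, the block is determined with precision $s^{1/2}$. By \eqref{e.sparse} there is a choice of label, between two values, at most once every $N_1$ steps. The total is at most $L^{C/\beta}\,2^{CL/N_1}s^{-d}$.
\end{proof}

\begin{lemm}\label{l.single}
With probability tending to one, no orbit of $G_v$ in $\Om_\tau$ comes $r^{1/2}$-close to $\Ga$ twice within $N$ steps.
\end{lemm}

\begin{proof}
Put $\rho=r^{1/2}$. Suppose that the visits occur at the times $0$ and $j$, with $N_1\le j\le N$. Record the class of the past up to weight $\rho$, and of the next $j+C\log(1/s)$ steps. There are at most $\rho^{-\theta}r^{-Cc_0}$ possibilities. Replace the past by that of a representative; this moves $x_0$ and $x_j$ by $O(\rho)$. Let $\cS$ consist of the representative's points at the times in $[-CL,j]$ and of the short periodic points. Earlier times have a negligible effect.

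Follow the orbit from time $j$ to its first fresh point $x_k$, and let $\varpi$ be the weight of $[j,k]$. By Lemma~\ref{l.fresh} and \eqref{e.cov}, the future from time $j$ up to weight $\rho$ has at most $r^{-C\beta}(\varpi/\rho)^\theta$ classes with weight comparable to $\varpi$ at the fresh point.

Consider the signed distances of $x_0$ and $x_j$ to their walls. Both walls are transverse to $E^{cu}$. Moving the variable at $x_1$ in the direction $E^{cu}$ changes the first distance at a rate comparable to $1$, and the second at a bounded rate. Moving the variable at $x_k$ in the direction $E^{cu}$ changes the second at a rate comparable to $\varpi$, and the first at a rate $O(\la^j\varpi)$. So both distances are $O(\rho)$ with probability at most $C\rho^2/(\sigma^2\varpi)$.

Summing over the classes, the total probability is at most
\[
r^{-Cc_0}\,\rho^{1-\theta}\,(\rho/\varpi)^{1-\theta}.
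\]
If the weight reaches $\rho$ before a fresh point appears, we use the first variable only, and get the same bound with $\varpi=\rho$. The sum over $j$ and over the dyadic values of $\varpi\ge\rho$ tends to zero.
\end{proof}

\subsection{Gaps at every point}

\begin{lemm}\label{l.gaps}
With probability tending to one the following holds for $G_v$. Let $\Sigma$ be a flat disk of dimension $\dim E^s$, let $B$ be a ball of radius $\rho\in[r,r^{1/2}]$, and let $1\le K\le1/r$. Let $Y$ be the set of points of $\Sigma\cap B$ that lie on a local unstable manifold uniformly transverse to $\Sigma$. Then $Y$ is covered by $r^{-\beta_0}K^\theta$ balls of radius $\rho/K$.

The same holds with stable and unstable exchanged.
\end{lemm}

\begin{proof}
It is enough to consider $r^{-C}$ choices of $\Sigma$ and $B$. Fix one, and let $n=CL$ satisfy $\la^n\le r^3$. Start with $\cS$ equal to the set of short periodic points.

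Follow a point $y\in Y$ backward to its first fresh point $y_{-k}$, or for $n$ steps if there is none. This gives one of $r^{-C\beta}$ classes. For each class, the backward image of $\Sigma$ contains a disk $\Sigma'$ of radius $Cs$ about $y_{-k}$. Let $\Phi\colon\Sigma'\to\Sigma$ be the forward map. By the graph transform, $\Sigma'$ and $\Phi$ have uniformly bounded $C^m$ norms. They do not depend on the fresh variable. A class with no fresh point contributes one tiny ball.

Call $y$ \emph{deep} if $\Phi$ maps the $\delta$-ball about $y_{-k}$ into $2B$. Since $\delta^m\le\rho$, interpolation between the $C^0$ and $C^m$ bounds shows that $\Phi$ is $(C\rho/\delta)$-Lipschitz on half of that ball. By \eqref{e.cov}, the local unstable manifolds meet $\Sigma'$ in a set covered by $C(K/\delta)^\theta$ balls of radius $\delta/K$. So the deep points are covered by $Cr^{-C\beta}(K/\delta)^\theta\le r^{-\beta_0}K^\theta$ balls of radius $\rho/K$.

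If some $y$ is not deep, choose a representative for its class, and for its further past up to weight $\delta$. Add the first $2n$ points of the resulting backward orbit to $\cS$, and start again. We show that, with overwhelming probability, this stops after a bounded number $q$ of rounds.

Each round has at most $r^{-C\beta}\delta^{-\theta}$ possible outcomes. Fix one. On cubes of side $r^{2/m}$, the map $\Phi$ is within $Cr^2$ of a polynomial map of degree $m$. A point that is not deep is within $\delta$ of the algebraic hypersurface on which this polynomial map meets $\partial(\frac32B)$. The $C\delta$-neighborhoods of these hypersurfaces have total volume at most $C\delta r^{-2/m}$ in $\Sigma'$, see \cite{Wo}.

The fresh variable translates the unstable manifold of the representative, up to the negligible effect of visits at least $N_0$ steps earlier. So this manifold meets the above neighborhoods with conditional probability at most $C\delta r^{-2/m}\sigma^{-d}$.

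We may switch off the perturbation before time $-2n$, as this moves the manifold by much less than $\delta$. The event then depends only on variables located near the points added to $\cS$ in this round. The fresh variable of each round is not among the variables of the earlier rounds. Hence the probabilities multiply, and $q$ rounds occur with probability at most
\[
\big(Cr^{-C\beta-2/m}\sigma^{-d}\,\delta^{1-\theta}\big)^q\le\delta^{q(1-\theta)/2}.
\]
For a large constant $q$ this beats the number $r^{-C}$ of choices of $\Sigma$ and $B$.
\end{proof}

Fix $v$ satisfying Lemmas~\ref{l.single} and~\ref{l.gaps}, and write $G$ for $G_v$. Take $K$ comparable to $r^{-\alpha_1}$. We obtain the following \emph{gap property}. For the part of $Y$ in a ball of radius $O(\rho)$, and any unit linear coordinate, every interval of length $\rho/100$ contains an interval of length $100\rho r^{\alpha_1}$ that misses the projection.

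\subsection{Proof of Proposition~\ref{p.contacts}}

Put
\[
R=r^{1-\kappa},\qquad \gamma=r^{1+\alpha_1},\qquad \rho=r^{1+\alpha},\qquad \ell=C\alpha L/\ve'.
\]
Then $e^{C\ell}\le r^{-\kappa/10}$ and $R\la^{N/2}\ll\rho$.

\smallskip\noindent\emph{Clusters.} For each wall choose one of its two sides. Let $\cC$ be the set of points of $\Ga$ within $r^{1-\kappa/2}$ of $x_0(\omega)$, for some $\omega\in\Om_\tau$ labelled by the chosen side at time $0$. Fix such an $\omega$, and use linear coordinates $(y,z)\in E^s(\omega)\times E^u(\omega)$ centered at $x_0(\omega)$.

By Lemma~\ref{l.single}, all such orbits through the $10R$-ball have the same labels for $|k|\le N/2$. So in this ball their local stable and unstable manifolds are parallel to the coordinate planes, with error $o(\rho)$. Let $Y\subset E^s(\omega)$ and $Z\subset E^u(\omega)$ be the traces of the unstable and of the stable manifolds. Lemma~\ref{l.gaps} applies to both.

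By the gap property at scale $R$, the components of the $Rr^{\alpha_1}$-neighborhood of $\cC$ have diameter at most $R$. Call the parts of $\cC$ in these components \emph{clusters}. For each cluster fix coordinates as above. Fix also a cut-off function $\chi$, equal to one on a neighborhood of the cluster of size $cRr^{\alpha_1}$ and supported in a neighborhood twice as large.

We perturb near the images of these supports under the first $2\ell+1$ iterates. By Lemma~\ref{l.single}, all these images are disjoint. We describe each perturbation at time $0$ and transport it by the corresponding composition of branches.

\smallskip\noindent\emph{Boxes.} Let $e$ span $E^{cu}(\omega)$. The wall is transverse to $e$, so its equation is
\begin{equation}\label{e.wall}
z_1+\nu(y)=\mathrm{const}+O(R^2),
\end{equation}
where $z_1$ is a linear form on $E^u(\omega)$ with $z_1(e)=1$. Complete $z_1$ by coordinates $z'$ that vanish on $e$.

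The set $Z$ is covered by disjoint coordinate boxes of diameter $O(r)$ whose boundaries are at distance at least $10\gamma$ from $Z$. Indeed, by the gap property each cube of a lattice of mesh $r$ lies in a slightly larger box whose face hyperplanes stay $10\gamma$ away from $Z$ within distance $O(r)$. Subdivide each box by the hyperplanes of its neighbors and discard repetitions.

\smallskip\noindent\emph{Stretching.} Let $I$ be the $z_1$-side of a box and $z_*$ its midpoint. Take a vector field on $I$ with derivative bounded by $2$, equal to $z_1-z_*$ in the middle, pointing outward, and vanishing within $\gamma$ of the ends. In time $C\log(r/\rho)$, its flow maps the $\rho$-neighborhood of $z_*$ over all the points at distance at least $2\gamma$ from the ends. Divide this flow into $\ell$ steps, each $c\ve'$-close to the identity in the $C^1$ sense.

Perform these steps at the iterates $\ell+1,\dots,2\ell$, as displacements in the direction $e$. Cut them off in $z'$ within $\gamma$ of the faces of the box, and multiply them by $\chi$.

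We check that the transported perturbations are $\ve'$-small. By domination, $\|DG^je\|\,\|dz_1\circ DG^{-j}\|\le C$, which controls the main term. Also $\|DG^je\|\,\|dz'\circ DG^{-j}\|\le C\la^j$. For $j\ge\ell$ this absorbs the factor $r/\gamma$ that comes from the cut-off in $z'$. The cut-off $\chi$ contributes at most $e^{C\ell}r^{\kappa-\alpha_1}$, and the non-linearity of the branches at most $e^{C\ell}Rr/\gamma$. Both tend to zero.

\smallskip\noindent\emph{Translation.} By the gap property at scale $r$, the components of the $\gamma$-neighborhood of $Y$ have diameter at most $r$. For each box, and the part $Y_0$ of $Y$ in each such component, we choose a number $\Theta\in[0,c\ve'\gamma]$ such that
\begin{equation}\label{e.avoid}
|\mathrm{const}-\nu(y)+\Theta-z_*|>C\rho\quad\text{for all }y\in Y_0 .
\end{equation}
This is possible. By Lemma~\ref{l.gaps}, the excluded values have measure at most $Cr^{-\beta_0}(r/\rho)^\theta\rho$, which is $o(\gamma)$.

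At the first iterate, translate by $\Theta e$. Cut off this translation at scale $\gamma$, in $y$ and near the faces of the box, and multiply it by $\chi$. This perturbation is also $\ve'$-small. Let $h$ be the union of all the perturbations just described.

\smallskip\noindent\emph{Conclusion.} Suppose that an orbit of $h\circ G$ in $W$ has $x_0=(y,z)\in\Ga$. Label it by the chosen side at time $0$. It is an $R$-pseudo-orbit of $G$, so it is $CR$-shadowed by an orbit of $G$. By Lemma~\ref{l.single}, during $[-N/2,N/2]$ it meets only the perturbations issued from time $0$.

Their total effect is to replace $x_0$ by a point $\hat x_0=(y,\hat z)$ with $|\hat z-z|\le Cr$. By \eqref{e.shadow}, the point $x_0$ belongs to $\cC$, so $\chi=1$ throughout. The same estimate shows that $y$ is $o(\rho)$-close to $Y$ and that $\hat z$ is $o(\rho)$-close to $Z$.

Thus $\hat z$ is well inside a box. The coordinates $z'$ were not changed, so the stretching acted with full strength. Hence, just before the stretching, the first coordinate was within $\rho$ of $z_*$. The translation then acted with full strength too, and $|z_1+\Theta-z_*|\le\rho$. This contradicts \eqref{e.wall} and \eqref{e.avoid}. \qed

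\subsection{Proof of Theorem~\ref{t.local}}

Apply Propositions~\ref{p.model}, \ref{p.thin} and~\ref{p.contacts}. All the perturbations can be supported in $V$ and taken $C^0$-small. We obtain a hyperbolic model whose maximal invariant set in $W$ minus the holes is disjoint from $\Ga$. For a smoothing supported close enough to $\Ga$, this maximal invariant set is hyperbolic. The same is true for all nearby diffeomorphisms.

Choose among these a diffeomorphism $g$ whose chain recurrent points are non-wandering \cite{BC}. Let $x$ be a chain recurrent point in a hole $H$, say for the forward direction. An orbit that starts in $H$ keeps $|z|<3/4$ and $|y|<1$ until it leaves $\BB$ through $|v|>2$. By Lemma~\ref{l.surgery}(3) it cannot come back afterwards. So the orbit segments that return near $x$ stay in $\BB$, and the whole orbit of $x$ stays there. Hence $x$ is the hyperbolic periodic point at the center of $H$.

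So $R(g)\cap\Inv_g(W)$ is contained in the union of a hyperbolic set and finitely many hyperbolic periodic orbits. \qed

\section{$C^1$-generic diffeomorphisms}\label{s.generic}

\subsection{Generic properties}

We use the following facts. The first holds for every diffeomorphism, and the others for $f$ in a residual set.

\begin{itemize}
\item[(G1)] A hyperbolic ergodic measure whose stable/unstable splitting is dominated is supported on a homoclinic class \cite{C}.
\item[(G2)] Every chain class that contains a periodic point is a homoclinic class \cite{BC}. A non-hyperbolic homoclinic class carries a non-hyperbolic ergodic measure \cite{CCGWY}.
\item[(G3)] Every ergodic measure is a limit of periodic measures, with convergence of the supports and of the exponents \cite{ABC}.
\item[(G4)] Either $f$ has a robust cycle, or it is not a limit of diffeomorphisms with one.
\item[(G5)] Let $\mathcal N$ be a finite union of closed balls from a fixed countable basis. The set of $g$ for which $R(g)\cap\Inv_g(\mathcal N)$ is hyperbolic is open. If $f$ lies in its closure, then $f$ lies in the set.
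\end{itemize}

The last two hold because the boundary of an open set is nowhere dense.

\begin{lemm}\label{l.structure}
Let $f$ be generic and without robust cycles. Let $S$ be a minimal set in an aperiodic class, and suppose that all its ergodic measures are hyperbolic with the same index $u$. Then, for $f$ or for $f^{-1}$, the set $S$ has a splitting $E^{ss}\oplus E^c\oplus E^{uu}$ with uniform strong bundles that satisfies {\rm(C1)}.
\end{lemm}

\begin{proof}
Consider the finest dominated splitting over $S$. By (G1), one of its bundles $E^c$ contains exponents of both signs. The bundles on either side of it have exponents of one sign for all measures, so they are uniform. We may assume that $\dim E^c>2$ and, reversing time if necessary, that $E^c$ contains at least two negative exponents.

We claim that $\la_u+\la_{u+1}<0$ for every ergodic measure on $S$. Otherwise, (G3) and a small perturbation give a saddle $P$, Hausdorff-close to $S$, with $\la_u+\la_{u+1}>0$. Its period is arbitrarily long and its domination inside $E^c$ is arbitrarily weak.

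By \cite{G1}, a perturbation that keeps the derivative along $P$ creates a homoclinic tangency. After a further perturbation the tangency is a limit of transverse homoclinic points. Then the homoclinic class of $P$ has no domination between the exponents $u$ and $u+1$.

Take a related saddle that mostly follows $P$. By \cite{BB} and the isotopic Franks lemma, we can make its exponents $u+1$ and $u+2$ equal while keeping it related to $P$. The class then has no domination between these exponents either. By \cite[Theorem 1]{BCDG}, these two failures of domination together with $\la_u+\la_{u+1}\ge0$ yield robust cycles after a perturbation. This contradicts (G4) and proves the claim.

If $E^c$ also contained two positive exponents, the claim for $f^{-1}$ would give the opposite inequality. So it contains only one. Areas in $E^c$ then have a negative exponent for every ergodic measure, so they are uniformly contracted.
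\end{proof}

\subsection{Proof of Theorem~\ref{t.main}}

Let $f$ be generic, and suppose that (a), (b) and (c) all fail. By (G2), every homoclinic class is hyperbolic. A robust cycle would put saddles of different indices in one class, so $f$ has none. Hyperbolic classes are isolated. Hence the union $A$ of the aperiodic classes is compact, and it is non-empty because $f$ is not hyperbolic.

Take a minimal set $S\subset A$. As (b) and (c) fail, Lemma~\ref{l.structure} applies. Replace $f$ by $f^{-1}$ if necessary. Choose a neighborhood $\mathcal N$ of $S$, as in (G5), so small that the splitting and its properties extend to $\Inv_f(\mathcal N)$. Put $X=A\cap\Inv_f(\mathcal N)$.

This set is critical. Its ergodic measures are hyperbolic, and by (G1) none of them has a dominated stable/unstable splitting. So each has exponents of both signs in $E^c$. With (C1) this gives (C2). Then (C3) follows from (G1).

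Let $\cU$ be any neighborhood of $f$, and let $U$ be given by Theorem~\ref{t.local}. Only finitely many hyperbolic classes meet $\Inv_f(\mathcal N)\setminus U$; let $\Lambda$ be their union. The rest of $R(f)\cap\Inv_f(\mathcal N)$ is a compact invariant subset of $U$, disjoint from $\Lambda$. Choose a compact neighborhood $W\subset U$ of it, and a neighborhood $V$ of $W$ whose closure misses $\Lambda$.

Let $g\in\cU$ be given by Theorem~\ref{t.local}. Since $g$ is $C^0$-close to $f$, every orbit in $R(g)\cap\Inv_g(\mathcal N)$ stays in $W$ or stays near $\Lambda$. Near $\Lambda$ the map $g$ is $C^1$-close to $f$. So $R(g)\cap\Inv_g(\mathcal N)$ is hyperbolic.

As $\cU$ is arbitrary, (G5) shows that $R(f)\cap\Inv_f(\mathcal N)$ is hyperbolic. Then $S$ is hyperbolic, and by (G1) its class contains a periodic point. This is a contradiction. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{c.zero}]
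A hyperbolic diffeomorphism has no such measure. In case (b), take the non-hyperbolic ergodic measure on its support. In case (c), some exponent has opposite signs for the two measures, and it vanishes for a convex combination of them.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.dg}]
Suppose that (c) holds and (b) fails. By (G2), the minimal set lies in an aperiodic class. By (G1), the global splitting is dominated at neither of the two indices. But in both settings there is at most one index that a measure on an aperiodic class can have without domination. So (a) or (b) holds.
\end{proof}

\end{document}
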